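# Constant-Quality Flow Sparsifiers Need Doubly Exponential Size

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $G$ be an undirected capacitated graph with $k$ terminals. A quality-$q$ flow sparsifier for $G$ is a graph that contains the terminals and reproduces, within a factor $q$, the congestion needed to route every set of demands among them. A cut sparsifier does the same for minimum cuts between sets of terminals. Chuzhoy asked how many vertices are needed for constant quality when Steiner vertices are allowed.

We show that for every constant $q$, quality-$q$ flow sparsifiers need $2^{2^{k^{\Omega(1)}}}$ vertices in the worst case, although a data structure of singly exponential size can store the same information. For cuts, we show that quality $1+\epsilon$ needs $2^{k^{\Omega(1/\epsilon^2)}}$ vertices for every small constant $\epsilon$, and that quality $1+1/\sqrt k$ needs $2^{2^{\Omega(k)}}$ vertices. These bounds are unconditional and hold for arbitrary sparsifiers.

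## 1 Introduction

Consider an undirected graph $G$ with edge capacities $c_e$, in which only a set $\mathcal T$ of $k$ terminals sends or receives traffic. We would like to replace $G$ by a small graph $H$, with $\mathcal T\subseteq V(H)$, that carries nearly the same traffic. The other vertices of $H$ are called *Steiner vertices*.

For $S\subseteq\mathcal T$, let $\operatorname{MinCut}_G(S)$ be the least capacity of a cut separating $S$ from $\mathcal T\setminus S$. For a set $D$ of demands between terminals, let $\eta(G,D)$ be the least congestion of a fractional routing of $D$. Then $H$ is a *quality-$q$ cut sparsifier* if, for all $S$,
$$\operatorname{MinCut}_G(S)\le \operatorname{MinCut}_H(S)\le q\operatorname{MinCut}_G(S).$$
It is a *quality-$q$ flow sparsifier* if $\eta(H,D)\le\eta(G,D)\le q\,\eta(H,D)$ for all $D$.

Moitra [Moi09] and Leighton and Moitra [LM10] studied sparsifiers without Steiner vertices. In that setting quality $O(\log k/\log\log k)$ is achievable and quality $\tilde\Omega(\sqrt{\log k})$ is necessary [Moi09, LM10, MM10]. For cuts, Naor [Nao26] recently improved the upper bound to $O(\sqrt{\log k})$.

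Chuzhoy [Chu12] used Steiner vertices to reach constant quality. Her sparsifiers have size $O(C^3)$ for cuts and $C^{O(\log\log C)}$ for flows, where all capacities are at least 1 and $C$ is the total capacity at the terminals. She asked what size is needed as a function of $k$ alone.

For flows, Andoni, Gupta and Krauthgamer [AGK14] built a data structure of $(O(\epsilon^{-1}\log k))^{k^2}$ words that approximates every $\eta(G,D)$ within $1+\epsilon$. They asked for a graph of bounded size that does the same, even with quality $O(1)$. Exact flow sparsifiers have unbounded size [KM23], as do contraction-based ones of quality very close to 1 [CT24]. For large constants, the best published lower bound we know is that of Chen, Tan and Yang [CTY26]. It has the form $k^{1+o(1)}$ and applies to contractions and their convex combinations.

For cuts, $2^{2^k}$ vertices suffice even at quality 1 [HKNR98]. Quality 1 requires $2^{\Omega(k)}$ vertices [KR13, KR14], and doubly exponentially many if only contractions are allowed [KPZ19]. At quality $1+\epsilon$, contractions require $k^{\tilde\Omega(1/\epsilon)}$ vertices [CT25].

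The data structure of [AGK14] shows that counting the possible approximate answers cannot give more than a singly exponential lower bound. We show that graphs can be exponentially larger than this data structure.

**Our Results and Techniques.** We begin with cuts, where the proof is simpler.

**Theorem 1.** *There are constants $c,\epsilon_0>0$ such that for all $0<\epsilon\le\epsilon_0$ and $k\ge1/\epsilon^2$, some graph with $k$ terminals has no quality-$(1+\epsilon)$ cut sparsifier with fewer than*
$$2^{(2\epsilon^2k)^{c/\epsilon^2}}$$
*vertices.*

This excludes size $2^{\operatorname{poly}(k/\epsilon)}$. At $\epsilon=1/\sqrt k$ the bound is $2^{2^{ck}}$, which matches [HKNR98] up to the constant $c$.

Each flow path in our graph has a hidden *state*, drawn from a doubly exponential set. As the path advances, its state moves along an expander. Each state has a *table* of exponential length, and gadgets called *gates* allow the demands to read its entries.

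In a sparsifier, we cut the routings of different demands into pieces and splice the pieces together. The spliced flow must be approximately routable in $G$, and this forces the edges of the sparsifier to carry consistent tables. The tables are probabilistically checkable proofs, so we can decode a state from each edge. Expansion then shows that more than half of all states occur.

Our main result applies to every constant quality.

**Theorem 2.** *There is a constant $c$ such that for all $q\ge2$ and $k\ge2^{q^c}$, some graph with $k$ terminals has no quality-$q$ flow sparsifier with fewer than*
$$2^{2^{k^{\delta}}}$$
*vertices, where $\delta=q^{-c}$.*

A factor $q$ of spare capacity creates two difficulties. First, different routings may barely overlap, which prevents splicing. We therefore run many independent *tracks* in parallel. The edge used by a path reveals only $O(\log q)$ bits about the demands, so it reveals almost nothing about some track. Second, one inconsistency costs only a constant factor in congestion. We therefore test each path many times inside a graph of large girth, where every failed test forces a separate detour through a terminal.

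Several ingredients come from elsewhere. We use assignment testers, also called PCPs of proximity [BGHSV06, DR06, Din07]. The splicing and the choice of a track follow cut-and-paste and direct-sum arguments in communication complexity [BJKS04]. The gates draw on continuous flows [Str83] and on the design of periodic media with cheap hyperplanes [BK18]. We also use the duality between sparsifiers and metric extension [LM10, MM10], and the classical fact that Lipschitz maps into trees can be extended.

We prove no upper bounds, and our argument does not cover cut sparsifiers of large constant quality.

**Organization.** Section 2 collects the common tools. Sections 3 and 4 prove Theorems 1 and 2, and can be read independently.

## 2 Preliminaries and Notation

**General Notation.** Capacities are positive reals; scaling makes them at least 1. We merge parallel edges of a sparsifier, so $|E(H)|\le|V(H)|^2/2$. The *volume* of edge lengths $\ell$ is $\sum_ec_e\ell_e$. We write $[n]=\{1,\dots,n\}$, and $\mathbf 1_v$ for the indicator vector of $v$. It suffices to construct graphs with at most $k$ terminals, since pendant terminals can be added.

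A family of hyperplanes divides a box, or all of space, into *cells*. A *wall* is a common facet of two cells. The *arrangement graph* has a vertex for each cell and an edge for each wall. A vector field induces a flow in this graph, given by its flux through the walls.

**Table Systems.**

**Definition 1.** A *table system* consists of a finite set $\Omega$ of states, permutations $\pi_1,\dots,\pi_5$ of $\Omega$, a set $X\supseteq[5]$ of addresses, an alphabet $\Sigma$, and a table $A_v:X\to\Sigma$ for each $v\in\Omega$. A *query* is a triple $(x,i,y)\in X\times[5]\times X$. A pair $(\alpha,\beta)\in\Sigma^2$ is *forbidden* for this query if no state $v$ has $A_v(x)=\alpha$ and $A_{\pi_i(v)}(y)=\beta$.

**Definition 2.** A *model* consists of finite probability spaces $(P,\mu)$ and $(P',\mu')$, couplings $\lambda_1,\dots,\lambda_5$ of $\mu$ and $\mu'$, and distributions $a_x(p)$ and $a'_y(p')$ on $\Sigma$. It answers a query $(x,i,y)$ by drawing $(p,p')\sim\lambda_i$ and then, independently, $\alpha\sim a_x(p)$ and $\beta\sim a'_y(p')$.

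Small models make mistakes. The following theorem is proved in the Appendix.

**Theorem 3.** *There are a constant $0<\gamma<1$ and a finite alphabet $\Sigma$ with the following property. For every large enough $M$ there are a table system with $|X|\le M$ and $|\Omega|\ge2^{M^\gamma}$, and a distribution $\mathcal Q$ on queries, such that every model with $|P|\le|\Omega|/2$ answers a query drawn from $\mathcal Q$ with a forbidden pair with probability at least $\gamma$.*

**Splicing.** Let $\mu_0,\dots,\mu_r$ be distributions on finite sets $P_0,\dots,P_r$. For $j\in[r]$, let $\Lambda_j$ be a distribution on *pieces*, each having a left end in $P_{j-1}$ and a right end in $P_j$. Let $\delta_j$ be the total variation distance of the left end from $\mu_{j-1}$, plus that of the right end from $\mu_j$.

**Lemma 1.** *There is a random sequence $p_0,F_1,p_1,\dots,F_r,p_r$, with $p_j\sim\mu_j$ and $F_j\sim\Lambda_j$, such that:*

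1. *The law of $(p_{j-1},F_j,p_j)$ depends only on $\mu_{j-1},\Lambda_j,\mu_j$.*
2. *Given $p_j$, the earlier variables are independent of the later ones.*
3. *With probability at least $1-\sum_j\delta_j$, every $F_j$ has ends $p_{j-1},p_j$. In this case we say that the sequence* fits.

**Proof.** Couple the two ends of $F_j$ optimally with $\mu_{j-1}$ and $\mu_j$, independently given $F_j$. This defines the law of each triple. Generate the triples from left to right, each conditioned on its first entry. ∎

**Observation 1.** Suppose the $\mu_j$ are fixed, and $\Lambda_j,\Lambda_{j+1},\Lambda_{j+2}$ depend only on the coordinates $x,i,y$ of a query, respectively. Suppose also that $F_j$ and $F_{j+2}$ each determine a symbol of $\Sigma$. By properties 1 and 2, these symbols are the answer of a model with $P=P_j$ and $P'=P_{j+1}$.

**Covers.** A *cover* of a multigraph $\Gamma_0$ is a graph with a map onto $\Gamma_0$ that is bijective on the edges at each vertex. The next lemma is also proved in the Appendix.

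**Lemma 2.** *A connected loopless multigraph with $e\ge2$ edges has a connected cover of girth greater than $g$, in which every vertex has $e^{O(g)}$ preimages.*

## 3 Cut Sparsifiers

We derive Theorem 1 from the following statement.

**Theorem 4.** *There is a constant $K$ such that, for all positive integers $R,d$ with $Rd$ large enough, some graph with $O(K^2R4^d)$ terminals requires $2^{2^{\Omega(Rd)}}$ vertices in every cut sparsifier of quality $1+K^{-4}R^{-1/2}$.*

To obtain Theorem 1, take $d=1+\lfloor\log_4(\epsilon^2k)\rfloor$ and $R=\lfloor c'/\epsilon^2\rfloor$ for a small constant $c'$. Then there are at most $k$ terminals, $\epsilon\le K^{-4}R^{-1/2}$, and $Rd=\Omega(\epsilon^{-2}\log(2\epsilon^2k))$.

We now prove Theorem 4. Put $n=Rd$ and $\epsilon=K^{-4}R^{-1/2}$, and apply Theorem 3 with $M=\lfloor e^{n/8}\rfloor$. Implicit constants below do not depend on $K$.

In this section a flow is an antisymmetric edge function $f$ with $|f_e|\le c_e$. Let $\partial f$ be its vector of net outflows. For a vector $b$ and a labeling $u:V\to\{\pm1\}$, define
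$$\operatorname{err}_G(b)=\min_f\|\partial f-b\|_1,\qquad \operatorname{val}_G(u,b)=\langle u,b\rangle-\sum_{vv'\in E}c_{vv'}|u(v)-u(v')|.$$

**Claim 1.** *We have $\operatorname{err}_G(b)=\max_u\operatorname{val}_G(u,b)$. If $b$ is supported on the terminals, $C$ is the total capacity at the terminals of $G$, and $H$ is a quality-$(1+\epsilon)$ cut sparsifier, then*
$$\operatorname{err}_H(b)\le\operatorname{err}_G(b)\le\operatorname{err}_H(b)+2\epsilon C.$$

**Proof.** The minimax theorem gives the formula with $u\in[-1,1]^V$. Rounding $u$ at a uniformly random threshold preserves its value in expectation. For $b$ supported on the terminals, the formula becomes
$$\max_{S\subseteq\mathcal T}\big(b(S)-b(\mathcal T\setminus S)-2\operatorname{MinCut}_G(S)\big).$$
The inequalities follow because $\operatorname{MinCut}_G(S)\le C$. ∎

**The Gates.**

**Lemma 3.** *There are a set $Z$ of $O(K^2R4^d)$ control terminals and, for $x\in X$, zero-sum vectors $b_x\in\mathbb R^Z$ with nonzero entries, such that the following holds. For every division of $X$ into open and closed addresses, there is a graph $W$ containing $Z$ and two ports, $\mathrm{in}$ and $\mathrm{out}$, for which:*

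- *(C1) The total capacity at $Z$ and the ports is $O(K^3\sqrt R)$.*
- *(C2) For all $x$, $\operatorname{err}_W(b_x)=O(1/K)$. For open $x$, also $\operatorname{err}_W(b_x+\mathbf 1_{\rm in}-\mathbf 1_{\rm out})=O(1/K)$.*
- *(C3) Suppose the ports have equal labels, or they have labels $(+1,-1)$ and $x$ is closed. These labels extend to a labeling $u$ with $u=\operatorname{sgn}b_x$ on $Z$ and $\operatorname{val}_W(u,b_x)\ge-O(1/K)$.*

**Proof.** Choose $\theta^x\in\{\pm1\}^n$ at pairwise Hamming distance at least $n/4$. Greedy selection works, by Hoeffding's inequality.

Consider the box of points $(z_0,z)\in[-K\sqrt n,K\sqrt n]\times[-1,1]^n$. Divide all volumes and areas by $2^n$, so that $z$ has the uniform probability measure. Write $w_l=1-|z_l|$.

Take the arrangement graph of the hyperplanes $z_l=0$ for $l\in[n]$, and $\Pi_x=\{z_0+\langle\theta^x,z\rangle=0\}$ for closed $x$. A wall in $z_l=0$ has capacity equal to its area. A wall in $\Pi_x$ has capacity $\int\sum_lw_l\,dz$, integrated over its projection along $z_0$. Join $\mathrm{in}$ to every cell with a facet in $z_0=-K\sqrt n$, with capacity $n/64$ times the area of that facet. Join $\mathrm{out}$ to the opposite face in the same way.

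Split $[n]$ into $R$ groups of $d$ coordinates, and put $J=\lceil K^2\sqrt d\rceil$. The control terminals are the triples $(r,\varsigma,j)\in[R]\times\{\pm1\}^d\times[2J]$. Join $(r,\varsigma,j)$ to every cell whose sign pattern on group $r$ is $\varsigma$, with capacity half the volume of the cell. These edges have total capacity $2RJK\sqrt n=O(K^3n\sqrt R)$.

Fix $x$. Let $\xi_r=-\sum_l\theta^x_l\operatorname{sgn}z_l$, summed over group $r$, and let $\bar\xi_r$ be its truncation to $[-J,J]$. Both depend only on the sign pattern of the group. Let $b_x(r,\varsigma,j)$ be the total capacity at this terminal, with sign $+$ if $j\le J+\bar\xi_r(\varsigma)$ and sign $-$ otherwise. By symmetry, $b_x$ sums to zero.

At the end we multiply all capacities and all $b_x$ by $128/n$. This gives (C1). Until then we work with the unscaled quantities.

Saturating the control edges according to $b_x$ injects flow into the box at density $\bar\xi=\sum_r\bar\xi_r$. Put $\xi=\sum_r\xi_r$. The differences $\xi_r-\bar\xi_r$ are independent and symmetric, with second moments at most $\mathbb E\xi_r^4/J^2\le3d/K^4$. Hence
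$$\int|\xi-\bar\xi|\le2K\sqrt n\cdot\sqrt{3n}/K^2\le4n/K.\tag{1}$$

The field $(0,\theta^x_1w_1,\dots,\theta^x_nw_n)$ has divergence $\xi$ and no flux through the boundary of the box. Its flux density through $\Pi_{x'}$ is $\sum_l\theta^x_l\theta^{x'}_lw_l$. It therefore respects all capacities, and it saturates $\Pi_x$ if $x$ is closed. With (1), this proves the first part of (C2).

Let $Y$ be the set of $z$ having at most $n/8$ coordinates with $w_l<1/16$. By Markov's inequality, $Y$ has measure at least $1/2$. If $x$ is open, send $n/128$ further units from $\mathrm{in}$ to $\mathrm{out}$, uniformly along the lines over $Y$. Their density is at most $n/64$. Over $Y$, the unused density on each $\Pi_{x'}$ is
$$2\sum_{l:\,\theta^x_l\ne\theta^{x'}_l}w_l\ge n/64.$$
This proves the second part of (C2).

Finally, let $u=\operatorname{sgn}b_x$ on $Z$. Since $1-|u(v)-u(v')|=u(v)u(v')$, the value of $u$ is $\int u\bar\xi$ minus twice the capacity of the wall and port edges that it cuts. Giving all cells and ports one label yields value 0.

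For closed $x$, label a cell $+1$ exactly when $z_0+\langle\theta^x,z\rangle<0$ on it. By the divergence theorem, $\int u\xi$ is twice the capacity of $\Pi_x$. By Chebyshev's inequality, the port edges that are cut have capacity $O(n/K^2)$. Now (1) gives (C3). ∎

**The Graph.** We start from a directed *skeleton*. It has vertices $s_\alpha,t_\alpha$ for $\alpha\in\Sigma$, vertices $v^1,\dots,v^4$ for $v\in\Omega$, and *main arcs* $(v^1,v^2)$ and $(v^3,v^4)$. Its remaining arcs are *switches*. They and their endpoints form three zones.

1. Zone 1 has the switches $(s_\alpha,v^1)$, open at address $x$ when $A_v(x)=\alpha$.
2. Zone 2 has the switches $(v^2,\pi_i(v)^3)$ for $i\in[5]$, open only at address $i$.
3. Zone 3 has the switches $(v^4,t_\beta)$, open at address $y$ when $A_v(y)=\beta$.

A query $\sigma=(x,i,y)$ gives the zones the addresses $x,i,y$. The main arcs and open switches then form $|\Omega|$ *honest paths*, disjoint except at their ends. No honest path joins $s_\alpha$ to $t_\beta$ for a forbidden pair $(\alpha,\beta)$.

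Put $\omega=1/|\Omega|$. Each zone receives its own copy of $Z$ and two terminals $g^+,g^-$. A *one-way edge* from $a$ to $a'$ is an undirected path $g^-,a,a',g^+$ with capacities $\omega/2$. Here $g^-$ belongs to the zone of $a$, and $g^+$ to the zone of $a'$.

The *vector* of a one-way edge is $\frac\omega2(\mathbf 1_{g^+}-\mathbf 1_{g^-})$. It can be routed exactly, with or without $\omega$ further units from $a$ to $a'$. If $u(g^\pm)=\pm1$, the one-way edge has value 0 unless $(u(a),u(a'))=(+1,-1)$.

To obtain $G$, replace each main arc by a one-way edge. Replace each switch $(a,a')$ by its gate, scaled by $\omega$ and with $\mathrm{in}=a$, followed by a one-way edge from $\mathrm{out}$ to $a'$. The vertices $s_\alpha,t_\beta$ are also terminals. Let $\mathcal T_j$ be the terminals of zone $j$. By (C1), $\epsilon C=O(1/K)$.

For a query $\sigma$, let $b_\sigma$ be the sum of the vectors of all gates and one-way edges. Its restriction to $\mathcal T_j$ depends only on the address of zone $j$. For $S=\mathcal T_1$ and for $S=\mathcal T_1\cup\mathcal T_2$,
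$$b_\sigma(S)=-1/2,\qquad \operatorname{MinCut}_G(S)\le1/2.\tag{2}$$
Let $h_\sigma$ be the sum, over honest paths, of $\omega(\mathbf 1_{\rm start}-\mathbf 1_{\rm end})$.

**Claim 2.** *Both $\operatorname{err}_G(b_\sigma)$ and $\operatorname{err}_G(b_\sigma+h_\sigma)$ are $O(1/K)$. If $(\alpha,\beta)$ is forbidden for $\sigma$ and $\kappa\ge0$, then*
$$\operatorname{err}_G\big(b_\sigma+\kappa(\mathbf 1_{s_\alpha}-\mathbf 1_{t_\beta})\big)\ge2\kappa-O(1/K).$$

**Proof.** There are $O(1/\omega)$ gates, so the first statement follows by adding the flows of (C2) and those of the one-way edges.

For the second, label $s_\alpha$ and the honest paths starting there by $+1$. Label all other skeleton vertices, including $t_\beta$, by $-1$. Only closed switches lead from $+1$ to $-1$. In a switch $(a,a')$, give $\mathrm{out}$ the label $\min(u(a),u(a'))$. Set $u(g^\pm)=\pm1$ and extend by (C3). Every one-way edge has value 0, and every gate has value at least $-O(\omega/K)$. Apply Claim 1. ∎

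**The Sparsifier.** Let $H$ be a quality-$(1+\epsilon)$ cut sparsifier. By submodularity, it has nested minimum cuts for the two sets in (2). They divide $V(H)$ into sets $V_j\supseteq\mathcal T_j$, for $j=1,2,3$. Subdivide each edge from $V_1$ to $V_3$ by a vertex placed in $V_2$.

Let $P=E(V_1,V_2)$ and $P'=E(V_2,V_3)$, oriented forward. Each has capacity at most $(1+\epsilon)/2$. Let $\mu_1,\mu_2$ be the distributions on $P,P'$ proportional to capacity.

By Claims 1 and 2, $H$ has flows $f^0_\sigma$ and $f^1_\sigma$ realizing $b_\sigma$ and $b_\sigma+h_\sigma$ with error $O(1/K)$. By (2), their net flows across each of $P,P'$ are $-1/2$ and $1/2$, respectively, up to $O(1/K)$. At the cost of a further error $O(1/K)$, we may therefore assume
$$f^0_\sigma(e)=-c_e,\qquad f^1_\sigma(e)=c_e\qquad(e\in P\cup P').$$

Decompose $f^1_\sigma-f^0_\sigma$ into paths and cycles that follow its direction on every edge. The paths from the vertices $s_\alpha$ to the vertices $t_\beta$ have total weight at least $1-O(1/K)\ge1/2$. Each crosses $P$ once and $P'$ once. Normalize their weights to a distribution $\mathcal F_\sigma$. Before normalization, an edge $e\in P\cup P'$ carries at most $2c_e$. The two crossing edges are thus distributed within $O(1/K)$ of $\mu_1$ and $\mu_2$.

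For $\sigma=(x,i,y)$, put $\sigma_1=(x,1,1)$, $\sigma_2=(1,i,1)$ and $\sigma_3=(1,1,y)$. Let $\Lambda_j$ be the law of the part inside $V_j$ of a path from $\mathcal F_{\sigma_j}$. Its ends are the adjacent crossing edges, and the two outermost ends are trivial. Apply Lemma 1. The sequence fits with probability $1-O(1/K)$. By Observation 1, the indices of its terminals $s_\alpha,t_\beta$ are the answer of a model on $P,P'$.

Fix a forbidden pair, and let $2\kappa$ be the probability that the sequence fits and gives this pair. Take the flow that equals $f^0_{\sigma_j}$ inside $V_j$ and $-c_e$ on $P\cup P'$. It realizes $b_\sigma$ with error $O(1/K)$.

Add each spliced path from $s_\alpha$ to $t_\beta$, with weight half its probability. Inside $V_j$, the result lies between $f^0_{\sigma_j}$ and $f^1_{\sigma_j}$ on every edge. On $P\cup P'$ it lies in $[-c_e,c_e]$. So it is a flow, and
$$\operatorname{err}_H\big(b_\sigma+\kappa(\mathbf 1_{s_\alpha}-\mathbf 1_{t_\beta})\big)=O(1/K).$$
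Claims 1 and 2 give $\kappa=O(1/K)$.

The model therefore answers each query with a forbidden pair with probability $O(1/K)$. For a large constant $K$ this is less than $\gamma$. Theorem 3 gives $|P|>|\Omega|/2$. The original sparsifier has at least $|P|$ edges, and so at least $\sqrt{|\Omega|}=2^{2^{\Omega(n)}}$ vertices. This proves Theorem 4. ∎

## 4 Flow Sparsifiers

Theorem 2 follows from the next statement.

**Theorem 5.** *There is a constant $c_1\ge1$ such that, for all $q\ge2$ and integers $n\ge q^{c_1}$, some graph with at most $n^{q^{c_1}}$ terminals requires at least $2^{2^{\sqrt n}}$ vertices in every quality-$q$ flow sparsifier.*

Indeed, take $c=3c_1$ and $n=\lfloor k^{q^{-c_1}}\rfloor$. If $k\ge2^{q^c}$, then $n\ge q^{c_1}$ and $\sqrt n\ge k^{q^{-c}}$.

### 4.1 Proof of Theorem 5

We use the following parameters, each bounded by $q^{O(1)}$:
$$m_0=\lceil49q/\gamma\rceil,\qquad m_1=\lceil160qm_0/\gamma\rceil,\qquad m=m_0m_1,\qquad \rho=10qm,$$
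$$L=\lceil4m(24m_0/\gamma)^2\ln(2\rho)\rceil,\quad N=10|\Sigma|m^2,\quad h=|\Sigma|N^3,\quad g=\lceil2000qLm^2\rceil.$$
Apply Theorem 3 with $M=\lfloor e^{n/(3N)}\rfloor$.

**The Gates.** Choose words $\theta^x\in[N]^n$, for $x\in X$, that pairwise agree in at most $2n/N$ positions. Greedy selection works, by the Chernoff bound. Call the elements of $I=[n]\times[N]\times\Sigma$ *directions*, and define *blocks*
$$B_{x,\alpha}=\{(l,\theta^x_l,\alpha):l\in[n]\}.$$
Each block has $n$ directions, and distinct blocks share at most $2n/N$.

At most $(2|I|+1)^{2h}$ vectors of $\mathbb Z^I$ have $\ell_1$-norm at most $2h$. Choose a prime $\Delta$ larger than this bound and at most twice it. A random homomorphism and a union bound give a map $\chi:\mathbb Z^I\to\mathbb Z_\Delta$ whose kernel contains no nonzero vector of norm at most $2h$. Put $\chi_a=N\chi(e_a)$, where $e_a$ is the unit vector of direction $a$. These elements are distinct.

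**Lemma 4.** *For every division of the blocks into open and closed ones, there is a graph with ports indexed by $\mathbb Z_\Delta$ such that:*

- *(F1) For every open block $B$, it routes with congestion 1 the demands $1/(n\Delta)$ from port $z$ to port $z+\chi_a$, simultaneously for all $z\in\mathbb Z_\Delta$ and $a\in B$.*
- *(F2) For every closed block $B$, it has edge lengths of volume at most $5/N$ under which ports $z$ and $z+\chi_a$ are at distance at least 1, for all $z$ and all $a\in B$.*

**Proof.** Cut $\mathbb R^I$ into unit cubes by the hyperplanes $\zeta_a\in\mathbb Z$. Their walls are *grid walls*. For each closed block $B$ and each $w\in\{\pm1\}^B$, add the hyperplanes $\langle w,\zeta_B\rangle\in\mathbb Z$. Their walls are *$B$-walls*.

In the arrangement graph, give a grid wall capacity $N/n$ times its area. Give a $B$-wall capacity $2/\sqrt n$ times its area. Add a port for each unit cube, and join it to each cell of that cube with capacity twice the volume of the cell.

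This graph is $\mathbb Z^I$-periodic. The gate is its quotient by $\ker\chi$, with capacities divided by $\Delta$. We may therefore compute loads and volumes per unit cube of the periodic graph.

Let $B'$ be open. For each $a\in B'$, every port spreads $1/n$ units uniformly over its cube. This flow moves by $Ne_a$ along straight lines and is collected by the port of the cube it reaches. Its density in direction $a$ is $N/n$, so port edges and grid walls are not overloaded. A $B$-wall of area $A$ carries
$$|B\cap B'|\cdot\frac Nn\cdot\frac A{\sqrt n}\le\frac{2A}{\sqrt n}.$$
This proves (F1).

Now let $B$ be closed. Give port edges length $1/N$, give $B$-walls length $2^{1-n}/N$, and give grid walls length $1/h$. All other edges have length 0.

There are $2^{n-1}$ parallel families of $B$-walls. A generic unit segment in a direction of $B$ crosses each family once, so each family has capacity 2 per cube. The grid walls have capacity $N|I|/n=|\Sigma|N^2$ per cube. The volume is therefore $2/N+2/N+1/N$.

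Consider a path from port $z$ to port $z+\chi_a$, with $a\in B$. We may assume that it crosses fewer than $h$ grid walls. Lift it to the periodic graph. The offset $o$ between its first and last cubes satisfies $\chi(o-Ne_a)=0$ and $\|o-Ne_a\|_1\le2h$. Hence $o=Ne_a$.

On cells, define
$$\phi=\mathbb E_{w\in\{\pm1\}^B}\big[w_a\lfloor\langle w,\zeta_B\rangle\rfloor\big].$$
This is constant on each cell, and $|\phi-\zeta_a|\le1/2$. At a port, let $\phi$ be coordinate $a$ of the center of its cube. Then $\phi$ changes by at most 1 along a port edge, by at most $2^{1-n}$ across a $B$-wall, and not at all elsewhere. It changes by $N$ along the lifted path. Hence the path has length at least 1. ∎

**The Graph.** We first define a multigraph $\Gamma_0$. It is a sequence of nodes in which consecutive nodes are joined by a bundle of parallel edges.

- A *plain bundle* has $\Delta$ edges of weight $1/\Delta$, indexed by $\mathbb Z_\Delta$.
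- A *link bundle* has five edges of weight 1, indexed by $[5]$.
- A *reading stage* consists of $L$ nodes joined by plain bundles. Its $\tau$-th node belongs to *track* $\tau$.
- A *moving stage* consists of $L+1$ nodes joined by link bundles. Its $\tau$-th bundle belongs to track $\tau$.

A *round* consists of a reading stage, a moving stage and a second reading stage. The graph $\Gamma_0$ consists of a source node, $m$ rounds and a sink node. The source, the $3m$ stages and the sink are joined in order by $3m+1$ plain bundles, called *boundary bundles*.

Let $\Gamma$ be the cover given by Lemma 2, with girth greater than $g$. Its edges inherit their weights and indices. The terminals are the vertices over the source and the sink. Since $\Gamma_0$ has $n^{q^{O(1)}}$ edges, there are $n^{q^{O(1)}}$ terminals.

A *route* is a path in $\Gamma$ that goes from a source terminal to a sink terminal, always moving forward. It has at most $7Lm$ edges, so by the girth it is determined by its ends. At a reading node, a route *turns by $a$* if the index of its next edge minus that of its previous edge is $\chi_a$.

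We build $G$ over $\Gamma$, using state vectors $\mathbf v\in\Omega^L$.

- For each non-terminal vertex $u$ of $\Gamma$ and each $\mathbf v$, create a *site* $(u,\mathbf v)$. In a moving stage the site is one vertex. At a reading node of track $\tau$ it is a gate, in which $B_{x,\alpha}$ is open exactly when $A_{v_\tau}(x)=\alpha$.
- For a terminal $u$, every pair $(u,\mathbf v)$ denotes the single vertex $u$.
- For each forward edge $uu'$ of $\Gamma$ and each $\mathbf v$, create a *trunk edge* from $(u,\mathbf v)$ to $(u',\mathbf v')$, with capacity equal to its weight. For a plain edge, $\mathbf v'=\mathbf v$. For link $i$ of track $\tau$, obtain $\mathbf v'$ by applying $\pi_i$ to coordinate $\tau$.
- A trunk edge of index $z$ meets a gate at port $z$.

Finally, divide all capacities by the number of sites over one inner node of $\Gamma_0$. The trunk edges over a plain bundle now have total capacity 1, and those over a link bundle have total capacity 5. All trunk edges together have capacity at most $11Lm$.

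**Routable Demands.** A *scenario* $\sigma=(\sigma^1,\dots,\sigma^L)$ assigns a query to every round on every track. Thus each stage $r$ has a value $\sigma^\tau_r$ on track $\tau$: an address for a reading stage, and an element of $[5]$ for a moving stage.

A scenario defines a random walk through $G$, starting on a uniformly random trunk edge of the first bundle.

- At a gate of track $\tau$ with address $x$, the walk turns by a uniformly random direction of $B_{x,A_{v_\tau}(x)}$.
- In a link bundle, it takes the link prescribed by the scenario.
- It leaves a moving stage on a uniformly random forward edge.

By induction, the walk is uniform on the sites over every inner node and on the trunk edges over every plain bundle. Let $D_\sigma$ be the distribution of its pair of ends. By (F1), $\eta(G,D_\sigma)\le1$.

**Unroutable Demands.** Fix a track $\tau$ and one query for each round. A route *violates* a round with query $(x,i,y)$ if, for some forbidden pair $(\alpha,\beta)$, it does the following on track $\tau$ of that round. It turns by a direction of $B_{x,\alpha}$, then takes link $i$, and then turns by a direction of $B_{y,\beta}$. Let $\operatorname{viol}(R)$ be the number of rounds violated by a route $R$.

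**Lemma 5.** *If $D$ assigns demand $D(R)$ to the ends of each route $R$, then*
$$\sum_RD(R)\operatorname{viol}(R)\le3\,\eta(G,D).$$

**Proof.** Add the following three length functions on $G$.

1. Every edge at a terminal has length $1/2$.
2. Every trunk edge has length $1/(11Lm)$.
3. In each gate of track $\tau$, whose stage has address $x$, take $m$ times the sum of the lengths from (F2) over the closed blocks $B_{x,\alpha}$, $\alpha\in\Sigma$.

Each has volume at most 1; for the third, the bound is $2m\cdot m|\Sigma|\cdot5/N=1$. It suffices to show that a simple path $F$ joining the ends of $R$ has length at least $\operatorname{viol}(R)$.

Suppose it is shorter. Then it has fewer than $11Lm^2$ trunk edges. By the girth, its projection to $\Gamma$ and the route $R$ together form a tree. In particular, the projection uses every edge of $R$.

Split $F$ into segments at the terminals it visits. Each segment has length at least 1, so there are fewer than $\operatorname{viol}(R)$ segments. A site has exactly one trunk edge over each incident edge of $\Gamma$. Since $F$ is simple, the projection of a segment never backtracks, and so it is a simple path in the tree.

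Some segment covers the entry edges of two violated rounds. It must then follow $R$ through the whole of the earlier round, including its exit edge. On track $\tau$, it crosses two gates of that round whose states have $\tau$-th coordinates $v$ and $\pi_i(v)$.

Since $(\alpha,\beta)$ is forbidden, either $B_{x,\alpha}$ is closed in the first gate or $B_{y,\beta}$ is closed in the second. By (F2), the segment has length at least $m\ge\operatorname{viol}(R)$, a contradiction. ∎

Now let $H$ be a quality-$q$ flow sparsifier for $G$. We show in three steps that if $H$ is small, it routes demands that contradict Lemma 5.

**Step 1: Checkpoints.** Give the boundary edges of $\Gamma$ length 1, and all its other edges length $1/(7L)$. Regard edges as intervals, and let $d$ be the resulting metric. Every cycle has length greater than $16\rho$, so every ball of radius $4\rho$ is an isometrically embedded tree.

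Copy these lengths to the trunk edges of $G$, and give gate edges length 0. The volume is at most $5m$. Hence every demand set routable in $H$ with congestion 1 satisfies $\sum D(s,t)d(s,t)\le5qm$. By linear programming duality, $H$ has edge lengths $\ell$, with shortest-path metric $d_\ell$, such that
$$\sum_ec_e\ell_e\le\rho/2,\qquad d_\ell(s,t)\ge d(s,t)\quad(s,t\in\mathcal T).\tag{3}$$
Call a path between terminals of $H$ *short* if its length is at most $\rho$.

**Claim 3.** *We can subdivide the edges of $H$ by at most $3\rho|E(H)|$ new vertices, called* checkpoints, *splitting the edge lengths among the parts, and assign a boundary edge of $\Gamma$ to each checkpoint, so that:*

- *(a) $\sum_pc_p\le\rho$, where $c_p$ is the capacity of the edge containing checkpoint $p$.*
- *(b) A short path joining the ends of a route visits, in order, checkpoints $p_0,\dots,p_{3m}$ assigned to the boundary edges of that route.*
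- *(c) If two checkpoints are joined by a walk of length $\lambda$ using edges of short paths, then their boundary edges are at distance at most $2\lambda$.*

**Proof.** Let $u$ lie on a short path starting at a terminal $s$. For a point $z$ of $\Gamma$, put
$$f_u(z)=\max_{t\in\mathcal T}\big(d(z,t)-2d_\ell(u,t)\big).$$
If $d_\ell(u,t)>3\rho$, then (3) shows that the term of $t$ is smaller than the term of $s$. So only terminals in the ball $\mathcal B$ of radius $4\rho$ around $s$ matter.

On a tree, the maximum of two functions of the form $d(\cdot,a)+\text{const}$ again has that form. Indeed, either one dominates the other, or the new center is the point between their centers at which they are equal. Hence
$$f_u=d(\cdot,\Psi(u))+\text{const}\quad\text{on }\mathcal B$$
for some $\Psi(u)\in\mathcal B$.

Also $f_u(s)\le\rho$, while $f_u>2\rho$ outside $\mathcal B$. Thus $\Psi(u)$ is the unique minimizer of $f_u$ and does not depend on $s$. For a terminal $u$, (3) gives $f_u=d(\cdot,u)$, so $\Psi(u)=u$.

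If $e=uu'$ lies on the short path, then $|f_u-f_{u'}|\le2\ell_e$ everywhere. Evaluating at $\Psi(u)$ and $\Psi(u')$ gives
$$d(\Psi(u),\Psi(u'))\le2\ell_e.$$
Map $e$ at constant speed onto the unique shortest path between these two points.

Mark one point on every boundary edge, using a common uniformly random offset. Place a checkpoint on $e$ at the preimage of each mark in its image. The expected number of checkpoints on $e$ is at most $2\ell_e$, and the number never exceeds $2\rho+2\le3\rho$. By (3), some offset gives (a) and avoids the images of all original vertices.

Property (c) holds because the map stretches lengths by at most 2. For (b), the image of the short path is a walk in the tree $\mathcal B$ joining the ends of the route. The route lies in $\mathcal B$, so this walk visits its marks in order. ∎

Suppose from now on that there are at most $|\Omega|/2$ checkpoints.

**Step 2: Choosing a Track and Rounds.** For each scenario $\sigma$, route $D_\sigma$ in $H$ with congestion 1. By (3), at least half of the flow uses short paths. Discard the rest and renormalize. This gives a distribution on short paths with congestion at most 2.

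Draw $\sigma$ with all its queries independent and distributed as $\mathcal Q$. Then draw a path $F$ from its distribution. Let $p_0,\dots,p_{3m}$ be the checkpoints given by (b), and let $\mu_r$ be the law of $p_r$.

These checkpoints divide $F$ into an initial piece, a final piece, and a piece $F_r$ from $p_{r-1}$ to $p_r$ for each stage $r$. We record with each piece the corresponding part of the route.

For every $\sigma$ we have $\Pr[p_r=p\mid\sigma]\le2c_p$. By (a), this conditional law has relative entropy at most $\ln(2\rho)$ from the distribution proportional to $c_p$. Hence the mutual information satisfies $I(\sigma;p_r)\le\ln(2\rho)$. The tracks are independent, so
$$\sum_{\tau=1}^L\sum_{r=0}^{3m}I(\sigma^\tau;p_r)\le\sum_{r=0}^{3m}I(\sigma;p_r)\le4m\ln(2\rho).$$

Fix a track $\tau$ for which the inner sum is at most $(\gamma/(24m_0))^2$. By data processing and Pinsker's inequality, for every checkpoint index $r$ and every stage $r'$,
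$$\mathbb E\,\big\|\operatorname{law}(p_r\mid\sigma^\tau_{r'})-\mu_r\big\|_{\rm TV}\le\frac{\gamma}{24m_0}.\tag{4}$$

Next, divide the rounds into residue classes modulo $m_1$. Each class has $m_0$ rounds. Since $F$ is short, the pieces of some class have expected total length at most $\rho/m_1=10qm_0$. Call the rounds and stages of this class *tested*.

Call a piece of a tested stage *local* if its length is at most $m_1/4$. By Markov's inequality,
$$\sum_{r\text{ tested}}\Pr[F_r\text{ is not local}]\le40qm_0/m_1\le\gamma/4.\tag{5}$$

Local pieces of different tested rounds never share an edge, even when they come from different scenarios. Otherwise, by (c), two boundary edges of those rounds would be at distance at most $m_1$. But at least $3m_1-4>m_1$ whole boundary bundles separate them.

**Step 3: Splicing.** Let $\xi$ be a possible value of $\sigma^\tau$. For a tested stage $r$, let $\Lambda_r$ be the law of $F_r$ conditioned only on $\sigma^\tau_r=\xi_r$. For every other piece, including the initial and final ones, use its unconditioned law.

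Apply Lemma 1 to these laws and the distributions $\mu_r$, with trivial outermost ends. Call the outcome *good* if it fits and all its tested pieces are local.

Draw $\xi$ from the law of $\sigma^\tau$. There are $3m_0$ tested stages, and the ends of all other pieces have exactly the laws $\mu_r$. By (4), the sequence fails to fit with probability at most $\gamma/4$. Averaged over $\xi$, each piece has its original law. By (5), the outcome is therefore good with probability at least $1-\gamma/2$.

The piece of a tested reading stage $r$ turns, on track $\tau$, by a direction of $B_{\xi_r,\alpha}$ for a unique symbol $\alpha$. The piece of a tested moving stage $r$ takes link $\xi_r$ on this track. By Observation 1, the two symbols of a tested round are the answer of a model whose set $P$ consists of checkpoints.

Let $U$ count the tested rounds whose symbols form a forbidden pair. Theorem 3 gives $\mathbb EU\ge\gamma m_0$. Since $U\le m_0$, we can fix $\xi$ so that
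$$\mathbb E[U\cdot\mathbf 1_{\rm good}]\ge\gamma m_0/2>24q.\tag{6}$$

In a good outcome, the pieces join into a walk between terminals of $H$. The recorded parts of routes also join, because a checkpoint determines its boundary edge. They form a route with the same ends as the walk. This route violates at least $U$ rounds for the track $\tau$ and the queries $\xi$.

Send flow along each good outcome equal to its probability, and let $D$ be the resulting demands. The unconditioned pieces together cause congestion at most 2, since they are distributed as disjoint parts of $F$. Each tested stage causes congestion at most 2. An edge lies on local pieces of at most three stages. Hence $\eta(H,D)\le8$, and so $\eta(G,D)\le8q$.

Lemma 5 now gives $\sum_RD(R)\operatorname{viol}(R)\le24q$, contradicting (6).

There are therefore more than $|\Omega|/2$ checkpoints. The original sparsifier satisfies
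$$|V(H)|^2\ge2|E(H)|\ge\frac{|\Omega|}{3\rho}\ge\frac{2^{M^\gamma}}{3\rho},\qquad M=\lfloor e^{n/(3N)}\rfloor.$$
Since $N$ and $\rho$ are $q^{O(1)}$, this gives $|V(H)|\ge2^{2^{\sqrt n}}$ when $n\ge q^{c_1}$ and $c_1$ is large enough. This proves Theorem 5. ∎

## Appendix A: List of Parameters

The parameters of Section 4 are as follows.

| Parameter | Order | Role |
|---|---|---|
| $m_0$ | $O(q)$ | Number of tested rounds |
| $m_1$ | $O(q^2)$ | Spacing of tested rounds |
| $m$ | $O(q^3)$ | Number of rounds |
| $\rho$ | $O(q^4)$ | Length bound for short paths |
| $L$ | $O(q^5\log q)$ | Number of tracks |
| $N$ | $O(q^6)$ | Distance traveled inside a gate |
| $h$ | $O(q^{18})$ | Bound on grid crossings |
| $g$ | $O(q^{12}\log q)$ | Girth bound for $\Gamma$ |

## Appendix B: Proofs Omitted from Section 2

### B.1 Proof of Theorem 3

We use three known results. Distances between words are relative Hamming distances.

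*Expanders* (Margulis and Gabber–Galil; see [HLW06, Section 8]). On $\Omega=\mathbb Z_T^2$, let $\pi_2,\dots,\pi_5$ send $(a,b)$ to
$$(a+2b,b),\quad(a+2b+1,b),\quad(a,b+2a),\quad(a,b+2a+1).$$
There is an absolute constant $c_2>0$ such that $\sum_{i=2}^5|S\,\triangle\,\pi_i(S)|\ge c_2|S|$ whenever $|S|\le|\Omega|/2$.

*Codes* (Gilbert–Varshamov). There is a linear encoding $\operatorname{Enc}$ of $2r$ bits into $O(r)$ bits with distance at least $1/4$.

*Assignment testers* ([Din07]; see also [GM07]). There are a finite alphabet $\Sigma_0\supseteq\{0,1\}$ and a constant $c_3>0$ with the following property. Every Boolean circuit with input variables $Y$ has a polynomial-size system of two-variable constraints over $\Sigma_0$, on variables $Y'\supseteq Y$, such that:

- Every accepted input extends to an assignment satisfying all constraints.
- Every extension of an input at distance $\delta$ from the accepted inputs violates at least a $c_3\delta$ fraction of the constraints.

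**The System.** Take $T=2^r$, identify states with strings of $2r$ bits, and let $\pi_1$ be the identity. Put
$$W(v)=\big(\operatorname{Enc}(\pi_1(v)),\dots,\operatorname{Enc}(\pi_5(v))\big).$$
A circuit of size $\operatorname{poly}(r)$ accepts exactly these words: it recovers $v$ from the first part by linear algebra, and re-encodes. Let $y_{i,l}$ denote input bit $l$ of part $i$. Apply the assignment tester, and fix a satisfying extension of each $W(v)$.

The addresses are the variables and the constraints; any five of them also receive the names $1,\dots,5$. The table $A_v$ gives the value of a variable, or the pair of values in a constraint. Thus $\Sigma=\Sigma_0\cup\Sigma_0^2$, $|X|\le\operatorname{poly}(r)$ and $|\Omega|=4^r$. Choosing $r=M^{\Omega(1)}$ gives the required sizes when $\gamma$ is small.

The distribution $\mathcal Q$ chooses one of three types of query with equal probability:

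1. $(C,1,y)$, for a uniformly random constraint $C$ and a random one of its two variables $y$;
2. $(y,1,y)$, for a uniformly random $y\in Y$;
3. $(y_{i,l},i,y_{1,l})$, for uniformly random $i$ and $l$.

**Decoding.** Suppose a model gives a forbidden answer with probability less than $\gamma$. Implicit constants below do not depend on $\gamma$.

Replace each $a_x(p)$ and $a'_y(p')$ by its most likely symbol. This multiplies the probability of a forbidden answer by at most $|\Sigma|^2$. If a chosen symbol occurs at its address in no table, replace it by one that does; this cannot increase that probability. Each element $p$ of $P$ or $P'$ now has a deterministic table. Let $W_p$ be its restriction to $Y$.

If both type 1 queries for a constraint receive permitted answers from $(p,p')$, then the values that $p'$ gives its variables satisfy it. So $p'$ violates an $O(\gamma)$ fraction of the constraints on average. By the assignment tester, $W_{p'}$ is at expected distance $O(\gamma)$ from the set of words $W(v)$. The type 2 queries give the same conclusion for $W_p$.

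Let $\psi(p)$ and $\psi(p')$ be the states of the nearest such words. By the type 3 queries, under $\lambda_i$, part $i$ of $W_p$ and part 1 of $W_{p'}$ are at expected distance $O(\gamma)$. The triangle inequality and the distance of the code now give
$$\Pr_{(p,p')\sim\lambda_i}\big[\pi_i(\psi(p))\ne\psi(p')\big]=O(\gamma)\qquad(i\in[5]).$$

**Expansion.** Let $\nu,\nu'$ be the laws of $\psi(p),\psi(p')$. We have shown that $\|\nu\circ\pi_i^{-1}-\nu'\|_1=O(\gamma)$ for every $i$. Since $\pi_1$ is the identity,
$$\sum_{i=2}^5\|\nu\circ\pi_i^{-1}-\nu\|_1=O(\gamma).$$
If $|P|\le|\Omega|/2$, every level set $S_t=\{v:\nu(v)>t\}$ with $t>0$ has at most $|\Omega|/2$ elements. The left side then equals
$$\int_0^\infty\sum_{i=2}^5|S_t\,\triangle\,\pi_i(S_t)|\,dt\ge c_2\int_0^\infty|S_t|\,dt=c_2.$$
This is a contradiction when $\gamma$ is a small enough constant. ∎

### B.2 Proof of Lemma 2

We follow Margulis [Mar82]. The matrices
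$$U=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad V=\begin{pmatrix}1&0\\2&1\end{pmatrix}$$
generate a free group. Hence the matrices $U_j=V^jUV^{-j}$, for $j\in[e]$, freely generate a subgroup. Their entries are $O(e^2)$.

A nonempty reduced word of length at most $g$ in the $U_j$ is a non-identity matrix with entries of size $e^{O(g)}$. All such words remain different from the identity modulo a large enough integer $T=e^{O(g)}$.

Orient and number the edges of the multigraph. If edge $j$ goes from $u$ to $u'$, join $(u,A)$ to $(u',AU_j)$ for every $A\in\mathrm{SL}_2(\mathbb Z_T)$. This defines a cover in which each vertex has at most $T^4$ preimages. A cycle of length at most $g$ would give a nonempty reduced word equal to the identity modulo $T$. Any connected component is therefore the required cover. ∎
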